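\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm,palatino,mdframed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\ASD}{\mathrm{ASD}}
\newcommand{\RNC}{\mathrm{RNC}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\smin}{\sigma_{\min}}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{\bf A Digit-by-Digit Approach to Matrix Spectral Analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}
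\maketitle

\begin{abstract}
Ben-Or and Eldar showed that an approximate spectral decomposition of a
Hermitian matrix can be computed, with logarithmic precision, by randomized
Boolean circuits of depth $O(\log^2 n)$ and size $\tilde O(n^{\omega+1})$.
Their proof rests on eigenvalue repulsion for random matrices and on the theory
of low-discrepancy sequences. We give a short, self-contained proof that uses
neither. The signs of the iterates of $C\mapsto 2C^2-I$ encode the binary
digits of all the eigenvalues at once. A binary search on these digits assigns
a spectral subspace to each output column, and one polar decomposition turns
random vectors from these subspaces into an orthonormal basis. The computation
is a logarithmic-length chain of low-degree polynomials in matrices of norm at
most one, so its stability takes a single induction. A small change reduces the
size to $\tilde O(n^{\omega})$ at the same depth and precision, the bound that
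Ben-Or and Eldar conjectured.
\end{abstract}

\section{Introduction}

\subsection{General}

Diagonalizing a Hermitian matrix is one of the basic tasks of numerical linear
algebra. An exact answer cannot be written down in general, and individual
eigenvectors are ill-conditioned when eigenvalues are close. One therefore asks
for a decomposition with a small residual.

\begin{definition}\label{def:asd}
\textbf{Approximate Spectral Decomposition} -- $\ASD(A,\delta)$

\noindent
For an $n\times n$ Hermitian matrix $A$, a solution of $\ASD(A,\delta)$
consists of unit vectors $v_1,\dots,v_n$ and real numbers
$\lambda_1,\dots,\lambda_n$ such that
$$
\max_k\|Av_k-\lambda_kv_k\|\le\delta\|A\|
\qquad\text{and}\qquad
\Big\|A-\sum_{k}\lambda_kv_kv_k^H\Big\|\le\delta\|A\|.
$$
\end{definition}

For $\|A\|\le1$ this is at least as demanding as the definition in \cite{BE}.
As there, the accuracy is $\delta=1/\poly(n)$, with an arbitrary fixed
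polynomial. We want to keep three resources small together: the parallel time,
the number of Boolean operations, and the number of bits carried by each
arithmetic operation.

\subsection{Main Contribution}

We give a new proof of the main theorem of Ben-Or and Eldar \cite{BE}.

\begin{mdframed}
\begin{theorem}\label{thm:main}
For every Hermitian $A$ and every $\delta=1/\poly(n)$, the problem
$\ASD(A,\delta)$ is solved with probability at least $1-\delta$ by a log-stable
$\RNC^{(2)}$ algorithm of Boolean complexity $\tilde O(n^{\omega+1})$.
\end{theorem}
\end{mdframed}

In \cite{BE} the theorem is stated for $0\preceq A\preceq0.9I$. It is proved
with constant success probability, for circuits that receive discretized
Gaussian samples. Our circuits receive only unbiased bits. The proof uses the
spectral theorem, the singular value decomposition and textbook circuits for
integer arithmetic, and it is complete at the end of Section~\ref{sec:alg}.

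The extra factor of $n$ turns out to be spent only on computing traces.
Estimating them instead gives the complexity conjectured in the first open
question of \cite{BE}, although by a different algorithm from theirs.

\begin{mdframed}
\begin{theorem}\label{thm:fast}
Theorem~\ref{thm:main} holds with Boolean complexity $\tilde O(n^{\omega})$.
\end{theorem}
\end{mdframed}

\subsection{Overview of the Algorithm}

Write an eigenvalue of a Hermitian matrix $C$ of norm at most one as
$\cos\theta$. The map $C\mapsto2C^2-I$ doubles $\theta$, and the signs of
$\cos\theta,\cos2\theta,\cos4\theta,\dots$ are the binary digits of
$\theta/\pi$ in Gray code. Thus the matrix sign of the $j$-th iterate holds the
$j$-th digit of every eigenvalue. No sign depends on another, so all
$O(\log n)$ of them can be computed side by side. Adding a random multiple of
$I$ to the input keeps the iterates away from singularity and does not change
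any eigenvector.

Products of the corresponding projectors cut the space into orthogonal pieces,
on each of which $A$ is nearly a scalar. Traces give the dimensions of the
pieces. From each piece we take as many random vectors as its dimension, and we
orthonormalize them all by passing to the polar factor. Every vector in a piece
is an approximate eigenvector, so close or repeated eigenvalues never have to
be separated. The matrix sign is itself a polar factor, and one iteration
serves for both.

\subsection{Prior Art}

The table lists the closest results, for $\delta=1/\poly(n)$. Earlier
algorithms of depth $O(\log^2n)$ work with long integers; they are surveyed in
\cite{BE}.

\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
 & Boolean complexity & Parallel time & Bits of precision\\ \hline
Ben-Or and Eldar \cite{BE} & $\tilde O(n^{\omega+1})$ & $O(\log^2n)$ & $O(\log n)$\\ \hline
Banks et al.\ \cite{BGKS} & $\tilde O(n^{\omega})$ & see below & $O(\log^5n)$\\ \hline
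Shah \cite{Shah} & $\tilde O(n^{\omega})$ & see below & $O(\log n)$\\ \hline
Theorem~\ref{thm:fast} & $\tilde O(n^{\omega})$ & $O(\log^2n)$ & $O(\log n)$\\ \hline
\end{tabular}
\end{center}

The algorithms of \cite{BGKS,Shah} use spectral bisection, which goes back to
Beavers and Denman \cite{BD}; the first also handles non-Hermitian matrices.
They compute a matrix sign, restrict to two invariant subspaces by a QR
factorization, and recurse. Their main theorems bound work and precision. They
do not yield Theorem~\ref{thm:main}, because the sign iteration is nested
inside the recursion: counting the matrix products alone gives a depth bound of
$O(\log^3n)$. Shah's algorithm is the nearest to ours. It already uses the
Newton--Schulz iteration with random split points, and it needs no eigenvalue
gap.

Each of our ingredients is known. Reading digits by doubling an angle is
Kitaev's phase estimation \cite{Kitaev}, and phase estimation also inspired
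\cite{BE}. In the quantum setting, Rall \cite{Rall} sharpens each digit to a
projector by applying a polynomial, and Ta-Shma \cite{TaShma} shifts the
rounding boundaries at random. Eigensolvers built from matrix products appear
in \cite{AT,YL}, and random split points in \cite{BDD}. Counting eigenvalues by
a trace and finding the range of a projector from random vectors are standard
in bisection \cite{DDH,BGKS}. Our contribution is the arrangement: all signs
are computed in parallel, nothing is restricted to a subspace, and
orthonormalization happens once, at the end.

\subsubsection{Comparison to the quasi-random proof}

The only earlier proof of Theorem~\ref{thm:main} that we know is that of
\cite{BE}. It isolates one eigenvector at a time, which requires a chain of
results. A Gaussian perturbation creates gaps, by a theorem of Nguyen, Tao and
Vu \cite{NTV}. A second perturbation makes the eigenvalues nearly independent
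Gaussians. These are approximated by mixtures of uniform variables, to which an
extension of Niederreiter's discrepancy bounds \cite{Nied} is applied. A random
filter then isolates an eigenvector with noticeable probability, and the
samples are tested, collected and cleared of duplicates.

None of this is needed below. The proof of Theorem~\ref{thm:main} has two
probabilistic steps, and both are the same remark: among points spaced $\gamma$
apart, at most one is closer than $\gamma/2$ to a given point.

\subsection{Open Questions}

\begin{enumerate}
\item Can the same bounds be met deterministically? The main obstacle in our
approach is finding a well-conditioned basis for the range of a projector.
\item We make no attempt to optimize the constant in the precision. Can the
$\log(1/\delta)+O(\log n+\log\log(1/\delta))$ bits of \cite{Shah} be achieved
with only $O(\log(n/\delta))$ rounds of matrix products?
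\end{enumerate}

\tableofcontents

\section{Preliminaries}

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for
the Frobenius norm, $Y^H$ for the conjugate transpose and $\smin(Y)$ for the
least singular value. Logarithms are binary. We assume $n\ge2$ and
$0<\delta\le1/2$, and put
\begin{equation}\label{eq:par}
L=\lceil\log(n/\delta)\rceil+10,\qquad N=2^L,\qquad
\Gamma=\{\,i/N^2:\ i=0,1,\dots,N^2-1\,\}.
\end{equation}
Thus $L=O(\log n)$ and $N\ge2^{10}n/\delta$. Sampling uniformly from $\Gamma$
takes $2L$ random bits.

\subsection{Definitions}

\subsubsection{Input and output}

The entries of $A$ are binary fixed-point numbers of $O(\log n)$ bits. The case
$A=0$ is trivial. Otherwise we scale by a power of two so that the largest real
or imaginary part of an entry, in absolute value, lies in $[1/(4n),1/(2n))$.
Definition~\ref{def:asd} is invariant under scaling, so from now on
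\begin{equation}\label{eq:norm}
1/(4n)\le\|A\|\le1 .
\end{equation}
Longer entries may be truncated after this scaling; the analysis treats that as
one more rounding error. A circuit specifies a unit vector by a fixed-point
vector in the same direction. Our output vectors have length within $N^{-2}$ of
$1$, and the bounds hold whether or not they are normalized.

\subsubsection{Complexity}

An $\RNC^{(2)}$ algorithm is a uniform family of Boolean circuits of fan-in
two, polynomial size and depth $O(\log^2n)$, with access to random bits. Its
Boolean complexity is its size. The notation $\tilde O$ hides powers of
$\log n$.

Fix any bilinear scheme with rational coefficients that multiplies $q\times q$
matrices using $q^\omega$ scalar products. Then $\omega\ge2$, and the infimum
of the possible values of $\omega$ is the exponent of matrix multiplication
\cite[Chapter 15]{BCS}. This is the usual meaning of charging $n^\omega$
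operations for a matrix product, as \cite{BE} does.

\subsubsection{Stable computation}

\begin{definition}
\textbf{Log-stable computation}

\noindent
The \emph{exact run} of an algorithm uses exact arithmetic. The \emph{$t$-bit
run} uses the same random bits and rounds each arithmetic operation to $t$
binary places. The algorithm is \emph{log-stable} if for every
$\eta=1/\poly(n)$ there is $t=O(\log n)$ such that the $t$-bit run uses only
numbers of $O(\log n)$ bits and its output is within $\eta$ of that of the
exact run.
\end{definition}

As in \cite{BE}, whose algorithm also branches on comparisons, this is required
on the event on which the algorithm is shown to succeed.

\section{Polar Factors}

The \emph{polar factor} of an invertible matrix $Y$ is the unitary matrix
$\pol(Y)=Y(Y^HY)^{-1/2}$. It is obtained by replacing each singular value of
$Y$ by $1$. For Hermitian $Y$, this replaces each eigenvalue by its sign. Let
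$\NS(Y)$ be the result of $9L$ steps of the classical Newton--Schulz iteration
$$
Y\mapsto(3Y-YY^HY)/2 .
$$
The following estimate is standard; see \cite[Chapter 8]{Higham} and
\cite{Shah}.

\begin{lemma}\label{lem:ns}
If $\|Y\|\le1$ then every iterate has norm at most $1$. If also
$\smin(Y)\ge N^{-4}$ then $\|\NS(Y)-\pol(Y)\|\le e^{-N}$.
\end{lemma}

\begin{proof}
One step keeps the singular vectors and applies $p(x)=x(3-x^2)/2$ to the
singular values. This polynomial maps $[0,1]$ to itself, and on that interval
$$
1-p(x)^2=(1-x^2)^2(1-x^2/4)\le(1-x^2)^2 .
$$
Since $2^{9L}=N^9$, a singular value $x\ge N^{-4}$ ends at a value $y\in[0,1]$
with $1-y\le1-y^2\le(1-N^{-8})^{N^9}\le e^{-N}$.
\end{proof}

\section{The Digits of the Spectrum}

For a shift $s\in\Gamma$ define
\begin{equation}\label{eq:C}
C_1=(A+sI)/2,\qquad C_{j+1}=2C_j^2-I\quad(1\le j<L).
\end{equation}
These are real polynomials in $A$, of norm at most $1$. When they are
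invertible, define for each word $w\in\{+,-\}^j$, $0\le j\le L$,
$$
P_w=\prod_{i=1}^{j}\frac{I+w_i\pol(C_i)}2 .
$$
This is the orthogonal projector onto the span of those eigenvectors of $A$ on
which $C_1,\dots,C_j$ have the signs $w_1,\dots,w_j$. The empty word gives $I$,
we have $P_w=P_{w+}+P_{w-}$, and distinct words of equal length give orthogonal
ranges.

\begin{lemma}\label{lem:digits}
\textbf{Most shifts are good}

\noindent
With probability at least $1-n/N$, a uniform $s\in\Gamma$ is \emph{good},
meaning that:
\begin{enumerate}
\item $\smin(C_j)\ge N^{-4}$ for $j=1,\dots,L$;
\item for every word $w$ of length $L$ there is a real $\mu_w$ with
$\|(A-\mu_wI)P_w\|\le\pi/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an eigenvalue $\lambda$ of $A$ write $(\lambda+s)/2=\cos\theta$ with
$\theta\in[0,\pi]$. The corresponding eigenvalue of $C_j$ is
$\cos(2^{j-1}\theta)$. As $s$ ranges over $\Gamma$, the values of $\cos\theta$
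are spaced $1/(2N^2)$ apart. So for each $\lambda$ and each integer $0<i<N$, at
most one shift violates
\begin{equation}\label{eq:far}
|\cos\theta-\cos(i\pi/N)|\ge1/(4N^2).
\end{equation}
This excludes at most $nN$ of the $N^2$ shifts. We show that the others are
good.

Bisect $[0,\pi]$ repeatedly, $L$ times. Let $\phi$ be the midpoint of the
interval that contains $\theta$ after $j-1$ bisections. It is an odd multiple
of $\pi/2^j$, and $|\theta-\phi|\le\pi/2^j$. Hence
\begin{equation}\label{eq:sin}
\cos(2^{j-1}\theta)=\pm\sin\big(2^{j-1}(\theta-\phi)\big),
\end{equation}
where the sign depends only on $\phi$, and the argument of the sine lies in
$[-\pi/2,\pi/2]$. By \eqref{eq:far},
$$
|\cos(2^{j-1}\theta)|\ge\tfrac12|\theta-\phi|
\ge\tfrac12|\cos\theta-\cos\phi|\ge1/(8N^2)\ge N^{-4},
$$
which is the first property. By \eqref{eq:sin}, the sign of
$\cos(2^{j-1}\theta)$ tells on which side of $\phi$ the angle $\theta$ lies.
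So the $L$ signs confine $\theta$ to an interval of length $\pi/N$, and hence
$\lambda=2\cos\theta-s$ to an interval of length at most $2\pi/N$. Take $\mu_w$
to be its midpoint.
\end{proof}

\section{Parallel Algorithm for ASD}\label{sec:alg}

\begin{mdframed}
\begin{algorithm}\label{alg:main}
\normalfont
Input: a Hermitian matrix $A$ satisfying \eqref{eq:norm}, and $\delta$.
\begin{enumerate}
\item \textbf{Sample:} Choose $s\in\Gamma$ and $g_1,\dots,g_n\in\Gamma^n$
uniformly and independently.

\item \textbf{Compute digits:} Form $C_1,\dots,C_L$ by \eqref{eq:C}. Compute
$S_j=\NS(C_j)$ for all $j$ in parallel.

\item\label{it:search} \textbf{Search:} Run processes $k=1,\dots,n$ in
parallel. Process $k$ starts with the matrix $P=I$ and the counter $r=k$. In
round $j=1,\dots,L$:
\begin{enumerate}
\item Compute $P^\pm=(I\pm S_j)P/2$, and the integer $d$ nearest to
$\re\tr P^+$.
\item If $r\le d$, choose $+$ and set $P\gets P^+$. Otherwise choose $-$ and
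set $P\gets P^-$, $r\gets r-d$.
\end{enumerate}
After the last round, set $x_k=Pg_k/n$.

\item \textbf{Orthonormalize:} Let $X$ have columns $x_1,\dots,x_n$. Compute
$V=\NS(X)$, and let $\Lambda$ be the diagonal matrix with
$\Lambda_{kk}=\re(V^HAV)_{kk}$. Return the columns of $V$ and the diagonal
entries of $\Lambda$.
\end{enumerate}
\end{algorithm}
\end{mdframed}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define the \emph{ideal run} to be the exact run with the last iterate of each
call $\NS(Y)$ replaced by $\pol(Y)$. In both the exact and the ideal run, the
matrices $C_j,S_j,P^\pm,X,V,\Lambda$ and all Newton--Schulz iterates have norm
at most $1$. This follows from Lemma~\ref{lem:ns} and, for $X$, from
$\|x_k\|\le n^{-1/2}$. We first show that the ideal run is correct, and then
that the other runs stay close to it.

\head{Correctness:}
Fix a good shift. We claim that after $j$ rounds, for each word $w$ of length
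$j$, exactly $\rank P_w$ processes have made the choices $w$, that they hold
$P=P_w$, and that their counters are $1,\dots,\rank P_w$. This is true for
$j=0$. In the next round these processes all find $d=\rank P_{w+}$. The first
$d$ of them move to $w+$. The remaining $\rank P_{w-}$ move to $w-$ and are
renumbered from $1$. This proves the claim.

Let $w(k)$ be the final word of process $k$. It depends on $s$ but not on
$g_1,\dots,g_n$. So by Claim~\ref{cl:smin} below, $\smin(X)\ge N^{-4}$ except
with probability $n/N^2$. Together with Lemma~\ref{lem:digits}, the event
$$
\mathcal G:\qquad s\text{ is good, and }\smin(X)\ge N^{-4}\text{ in the ideal run}
$$
has probability at least $1-2n/N\ge1-\delta$. Assume $\mathcal G$ from now on.

Group the indices $k$ by their words. Columns of $X$ from different groups are
orthogonal, so $X^HX$ is block diagonal, and so is $(X^HX)^{-1/2}$. Hence the
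$k$-th column of the unitary matrix $V=X(X^HX)^{-1/2}$ still lies in the range
of $P_{w(k)}$. These ranges are invariant under $A$, so $V^HAV$ is block
diagonal too. By Lemma~\ref{lem:digits} it is within $\pi/N$ of
$\diag(\mu_{w(1)},\dots,\mu_{w(n)})$, and therefore so is its diagonal part
$\Lambda$. Thus
\begin{equation}\label{eq:ideal}
\|AV-V\Lambda\|=\|A-V\Lambda V^H\|=\|V^HAV-\Lambda\|\le2\pi/N .
\end{equation}

\head{Stability:}
Call each of the following maps a \emph{step}:
\begin{gather*}
A\mapsto\frac{A+sI}2,\qquad C\mapsto2C^2-I,\qquad
Y\mapsto\frac{3Y-YY^HY}2,\qquad (S,P)\mapsto\frac{(I\pm S)P}2,\\
(\text{the $n$ final matrices }P)\mapsto X,\qquad (A,V)\mapsto\Lambda .
\end{gather*}
A chain of dependent steps has length at most $L+9L+L+1+9L+1\le21L$.

Suppose the operands of a step have norm at most $1$, and each is changed by an
arbitrary matrix of norm at most $\eps\le1$. Then the result changes by at most
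$7\eps$. Indeed, a product of two factors changes by at most $3\eps$, a product
of three by at most $7\eps$, and each column of $X$ by at most $\eps/\sqrt n$.
Now suppose that each step also commits an error of norm at most $u$, and allow
the same error in $A$. By induction, the error after $i$ steps is at most
$8^iu$, as long as this is at most $1$ and the same branches are taken. In
particular it is at most
\begin{equation}\label{eq:err}
8^{21L}u=N^{63}u .
\end{equation}

By Fact~\ref{fact:mm} below, the $t$-bit run has $u\le n^c2^{-t}$ for a
constant $c$. Choose $t=O(\log n)$ so that $u\le N^{-66}$, and compare with the
ideal run. By Lemma~\ref{lem:ns}, stopping an iteration short of the polar
factor counts as a further error of at most $e^{-N}\le N^{-66}$ in its last
step. So \eqref{eq:err} keeps all matrices within $2N^{-3}\le N^{-2}$ of their
ideal values, up to the first branch that differs. But then each trace is
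within $nN^{-2}<1/2$ of its ideal value, which is an integer. Hence no branch
differs, and the output $(\tilde V,\tilde\Lambda)$ is within $N^{-2}$ of the
ideal $(V,\Lambda)$.

Let $W$ be $\tilde V$, with or without its columns normalized. Then
$\|W-V\|\le3N^{-2}$, so by \eqref{eq:ideal}, \eqref{eq:par} and
\eqref{eq:norm},
$$
\|AW-W\tilde\Lambda\|,\ \|A-W\tilde\Lambda W^H\|
\ \le\ \frac{2\pi}N+\frac{21}{N^2}\ \le\ \frac7N\ \le\ \frac{\delta}{4n}
\ \le\ \delta\|A\| .
$$
Thus the $t$-bit run solves $\ASD(A,\delta)$.

The argument with $u=0$ shows that the exact run also takes the ideal branches.
We may therefore apply \eqref{eq:err} to the exact and $t$-bit runs directly.
Their outputs differ by at most $N^{63}n^c2^{-t}$, which is at most $\eta$ for
some $t=O(\log(N/\eta))$. So the algorithm is log-stable.

\head{Run time:}
By Fact~\ref{fact:mm}, each step and each trace has Boolean depth $O(\log n)$.
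The same holds for comparing $r$ with $d$ and selecting $P^+$ or $P^-$. The
total depth is $O(L\log n)=O(\log^2n)$. The algorithm performs $O(L^2+nL)$
matrix products, and these dominate the size, which is therefore
$\tilde O(n^{\omega+1})$.
\end{proof}

\subsection{Supporting Claims}

The first claim uses the familiar bound on $\smin$ by the distance from each
column to the span of the others; see for example \cite{RV}.

\begin{claim}\label{cl:smin}
Fix a good shift, and words $w(1),\dots,w(n)$ of length $L$ among which each
$w$ occurs $\rank P_w$ times. Let $X$ have columns $x_k=P_{w(k)}g_k/n$, with
$g_k\in\Gamma^n$ uniform and independent. Then $\smin(X)\ge N^{-4}$ with
probability at least $1-n/N^2$.
\end{claim}

\begin{proof}
Fix $k$ and condition on all $g_l$ with $l\ne k$. Only $\rank P_{w(k)}-1$ other
columns have the word $w(k)$, so the range of $P_{w(k)}$ contains a unit vector
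$y_k$ orthogonal to them. It is also orthogonal to the columns with other
words, and $y_k^Hx_k=y_k^Hg_k/n$.

Some coordinate of $y_k$ has modulus at least $n^{-1/2}$. Condition on all the
other coordinates of $g_k$. The $N^2$ possible values of $y_k^Hx_k$ are then at
least $\gamma=n^{-3/2}N^{-2}$ apart, so at most one has modulus less than
$\gamma/2$. By the union bound, with probability at least $1-n/N^2$ we have
$|y_k^Hx_k|\ge\gamma/2$ for every $k$.

In that case, given a unit vector $z$, pick $k$ with $|z_k|\ge n^{-1/2}$. Then
$$
\|Xz\|\ge|y_k^HXz|=|z_k|\,|y_k^Hx_k|\ge\frac1{2n^2N^2}\ge N^{-4}.
$$
\end{proof}

The second records standard properties of fast matrix multiplication (compare
\cite{DDHK}). We include a proof because we need Boolean depth, and not only
arithmetic depth.

\begin{fact}\label{fact:mm}
\textbf{Matrix products in logarithmic depth}

\noindent
Let $t=O(\log n)$. Two $n\times n$ matrices with entries of modulus $O(1)$,
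given to $t$ binary places, can be multiplied with every operation rounded to
$t$ places and with total error $n^{O(1)}2^{-t}$, where the exponent does not
depend on $t$. This computation uses numbers of $O(\log n)$ bits and has uniform
Boolean circuits of depth $O(\log n)$ and size $\tilde O(n^\omega)$. A sum of
$n$ numbers of $O(\log n)$ bits can be computed exactly in depth $O(\log n)$
and size $\tilde O(n)$.
\end{fact}

\begin{proof}
A complex product reduces to four real ones. Clear denominators in the fixed
bilinear scheme, so that it has integer coefficients and computes $m$ times the
product, for a constant $m$. Pad with zeros and apply it recursively for
$h=\lceil\log_qn\rceil$ levels. The resulting circuit has
$O(hq^{\omega h})=\tilde O(n^\omega)$ gates. It consists of $O(h)$ layers of
additions and subtractions, one layer of multiplications, $O(h)$ more layers of
additions and subtractions, and a division by $m^h$. An additive layer needs no
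rounding, and at most doubles magnitudes and errors. This gives the bounds on
the error and on the word length.

For the depth, view the numbers as integers modulo $2^b$ for a large enough
$b=O(\log n)$, and keep each in carry-save form, as an unevaluated sum of two
words. Additions and subtractions then have constant depth. Carries are
propagated only for the multiplication layer and the final division. These act
on $b$-bit words, so they take size $\poly(b)$ and depth $O(\log^2b)$ per
entry. A binary tree of carry-save additions gives the last assertion.
\end{proof}

\section{Reducing the Work}

Process $k$ uses its matrix $P$ only to obtain the vector $Pg_k$ and the
integers $d$. We now obtain $d$ from Hutchinson's trace estimator \cite{Hutch}.
The rank of a projector can be found exactly from a number of random probes
roughly equal to that rank, and a subspace of dimension $D$ is shared by
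exactly $D$ processes. So $O(\log n)$ probes per process suffice, if processes
with the same word pool their results.

\begin{mdframed}
\begin{algorithm}\label{alg:fast}
\normalfont
Replace item~\ref{it:search} of Algorithm~\ref{alg:main} by the following.

Put $R=16L+1$. Let $Y_0$ have columns $g_1/n,\dots,g_n/n$. Sample $n\times n$
matrices $Y_1,\dots,Y_{128R}$ with independent uniform entries $\pm1/n$, and
divide them into $R$ batches of $128$. Process $k$ keeps only its counter,
initially $k$, and the word of its choices. In round $j=1,\dots,L$:
\begin{enumerate}
\item \textbf{Probe:} Compute $Y_i^+=(I+S_j)Y_i/2$ for all $i\ge1$.
\item \textbf{Count:} For each batch, process $k$ averages $n^2\|Y_i^+e_l\|^2$
over all $i$ in the batch and all processes $l$ that have the same word as $k$.
Here $e_l$ is the $l$-th coordinate vector. It takes $d$ to be the integer
nearest to the median of the $R$ averages, and it chooses a sign and updates
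its counter as before.
\item \textbf{Update:} Let $\Sigma$ be the diagonal matrix of the $n$ chosen
signs. Set $Y_i\gets(Y_i+S_jY_i\Sigma)/2$ for all $i\ge0$.
\end{enumerate}
After the last round, set $X=Y_0$.
\end{algorithm}
\end{mdframed}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
\mbox{}

\head{Correctness:}
Fix a good shift, and a word $w$ of length less than $L$ with
$D=\rank P_w\ge1$. There are at most $nL$ such words. The set of $D$ processes
that reach $w$ in the ideal run of Algorithm~\ref{alg:main} does not depend on
the probes. Put $Q=P_{w+}$. For a uniform $\xi\in\{\pm1\}^n$,
$$
\|Q\xi\|^2=\tr Q+2\sum_{a<b}\re(Q_{ab})\,\xi_a\xi_b
$$
has mean $\rank Q$ and variance at most $2\|Q\|_F^2=2\rank Q\le2D$.

In each batch, these $D$ processes own $128D$ independent vectors $\xi$, namely
their columns of the initial matrices $nY_i$. The average of $\|Q\xi\|^2$ over
them has variance at most $1/64$. By Chebyshev's inequality, it misses
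$\rank Q$ by more than $1/4$ with probability at most $1/4$. By Hoeffding's
inequality, the median of the $R$ averages does so with probability at most
$e^{-R/8}\le N^{-2}$. Hence, with probability at least
$1-2n/N-nL/N^2\ge1-\delta$, the event $\mathcal G$ holds and all these medians
are accurate to within $1/4$.

Assume this. The update multiplies column $k$ of each $Y_i$ by $(I\pm S_j)/2$,
with the sign chosen by process $k$. By induction on $j$, the ideal run of
Algorithm~\ref{alg:fast} computes exactly the medians just considered, and
takes the same branches as the ideal run of Algorithm~\ref{alg:main}. So it
produces the same $X$.

\head{Stability:}
In the exact and ideal runs each $Y_i$ has norm at most $1$ throughout. The new
steps obey the same bound $7\eps$, and chains of steps are no longer than
before. So \eqref{eq:err} again keeps all matrices within $N^{-2}$ of their
ideal values while the branches agree. Each average, and hence each median,
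then moves by at most $3n^2N^{-2}+n^{O(1)}2^{-t}$, which is less than $1/4$ for
a suitable $t=O(\log n)$. So no branch differs, and the rest of the argument is
unchanged.

\head{Run time:}
A round consists of $O(L)$ matrix products performed in parallel, followed by
column norms, $n^2$ comparisons of words, $nR$ sums of $O(n)$ terms, and $n$
medians of $R$ numbers. It has depth $O(\log n)$, and size $\tilde O(n^2)$
apart from the products. The whole algorithm now performs $O(L^2)$ products. Its
depth is $O(\log^2n)$ and its size is $\tilde O(n^\omega)$.
\end{proof}

\begin{thebibliography}{DDHK07}

\bibitem[AT92]{AT}
L.~Auslander and A.~Tsao.
\newblock On parallelizable eigensolvers.
\newblock {\em Advances in Applied Mathematics}, 13:253--261, 1992.

\bibitem[BCS97]{BCS}
P.~B\"urgisser, M.~Clausen, and M.~A. Shokrollahi.
\newblock {\em Algebraic Complexity Theory}.
\newblock Springer, 1997.

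\bibitem[BD74]{BD}
A.~N. Beavers and E.~D. Denman.
\newblock A new similarity transformation method for eigenvalues and
  eigenvectors.
\newblock {\em Mathematical Biosciences}, 21:143--169, 1974.

\bibitem[BDD11]{BDD}
G.~Ballard, J.~Demmel, and I.~Dumitriu.
\newblock Minimizing communication for eigenproblems and the singular value
  decomposition.
\newblock Technical Report UCB/EECS-2011-14, UC Berkeley, 2011.

\bibitem[BE18]{BE}
M.~Ben-Or and L.~Eldar.
\newblock A quasi-random approach to matrix spectral analysis.
\newblock In {\em ITCS 2018}, LIPIcs 94, article 6. arXiv:1505.08126.

\bibitem[BGKS23]{BGKS}
J.~Banks, J.~Garza-Vargas, A.~Kulkarni, and N.~Srivastava.
\newblock Pseudospectral shattering, the sign function, and diagonalization in
  nearly matrix multiplication time.
\newblock {\em Foundations of Computational Mathematics}, 23, 2023.
  arXiv:1912.08805.

\bibitem[DDH07]{DDH}
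J.~Demmel, I.~Dumitriu, and O.~Holtz.
\newblock Fast linear algebra is stable.
\newblock {\em Numerische Mathematik}, 108:59--91, 2007.

\bibitem[DDHK07]{DDHK}
J.~Demmel, I.~Dumitriu, O.~Holtz, and R.~Kleinberg.
\newblock Fast matrix multiplication is stable.
\newblock {\em Numerische Mathematik}, 106:199--224, 2007.

\bibitem[Hig08]{Higham}
N.~J. Higham.
\newblock {\em Functions of Matrices: Theory and Computation}.
\newblock SIAM, 2008.

\bibitem[Hut89]{Hutch}
M.~F. Hutchinson.
\newblock A stochastic estimator of the trace of the influence matrix for
  Laplacian smoothing splines.
\newblock {\em Communications in Statistics -- Simulation and Computation},
  18:1059--1076, 1989.

\bibitem[Kit95]{Kitaev}
A.~Yu. Kitaev.
\newblock Quantum measurements and the Abelian stabilizer problem.
\newblock arXiv:quant-ph/9511026, 1995.

\bibitem[Nie92]{Nied}
H.~Niederreiter.
\newblock {\em Random Number Generation and Quasi-Monte Carlo Methods}.
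\newblock SIAM, 1992.

\bibitem[NTV17]{NTV}
H.~Nguyen, T.~Tao, and V.~Vu.
\newblock Random matrices: tail bounds for gaps between eigenvalues.
\newblock {\em Probability Theory and Related Fields}, 167:777--816, 2017.

\bibitem[Ral21]{Rall}
P.~Rall.
\newblock Faster coherent quantum algorithms for phase, energy, and amplitude
  estimation.
\newblock {\em Quantum}, 5:566, 2021. arXiv:2103.09717.

\bibitem[RV08]{RV}
M.~Rudelson and R.~Vershynin.
\newblock The Littlewood--Offord problem and invertibility of random matrices.
\newblock {\em Advances in Mathematics}, 218:600--633, 2008.

\bibitem[Sha24]{Shah}
R.~Shah.
\newblock Fast Hermitian diagonalization with nearly optimal precision.
\newblock arXiv:2408.09880, 2024. Conference version in {\em SODA 2025}.

\bibitem[TS13]{TaShma}
A.~Ta-Shma.
\newblock Inverting well conditioned matrices in quantum logspace.
\newblock In {\em STOC 2013}, pages 881--890.

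\bibitem[YL93]{YL}
S.-T. Yau and Y.~Y. Lu.
\newblock Reducing the symmetric matrix eigenvalue problem to matrix
  multiplications.
\newblock {\em SIAM Journal on Scientific Computing}, 14:121--136, 1993.

\end{thebibliography}
\end{document}
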